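\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,indentfirst}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{prob}{Problem}
\newtheorem{ques}{Question}
\newenvironment{demo}[1][Proof]{\noindent{\bf #1~: }}{\hfill$\Box$\medskip}

\def\DD{{\mathbb D}}\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\TT{{\mathbb T}}
\def\cD{{\cal D}}\def\cU{{\cal U}}\def\cV{{\cal V}}
\def\La{\Lambda}\def\De{\Delta}\def\eps{\varepsilon}
\def\Diff{\operatorname{Diff}}\def\Int{\operatorname{Int}}
\def\Rot{\operatorname{Rot}}\def\pr{\operatorname{pr}}

\begin{document}

\title{On the robustness of attractors:\\ $C^r$-tame diffeomorphisms which are $C^1$-wild}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $r>1$ and every closed manifold of dimension at least three, we build a
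non-empty $C^r$-open set of diffeomorphisms which are tame for the $C^r$ topology and
wild for the $C^1$ topology. Each of them has finitely many chain recurrence classes,
all $C^r$-robustly transitive. One of these classes is an attractor, and $C^1$-generic
perturbations replace it by infinitely many classes, none of which is an attractor.
Thus a $C^r$-robustly transitive attractor need not even be a $C^1$-limit of
$C^1$-robustly transitive ones. The examples are partially hyperbolic solenoid maps
with almost one-dimensional fibers.
\end{abstract}

\section{Introduction}

An attractor is a useful model for the long-term behavior of a system when it survives
the errors made in describing that system. Let $f$ be a diffeomorphism of a closed
manifold $M$, and let $U$ be an \emph{attracting region}, that is, a non-empty compact
set with $f(U)\subset\Int U$. The set $\La_f=\bigcap_{n\ge0}f^n(U)$ is an
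\emph{attractor} if it is transitive. It is \emph{$C^r$-robustly transitive} if $\La_g$
is transitive for all $g$ in a $C^r$-neighborhood of $f$.\footnote{For non-integer $r$,
$C^r$ is the usual H\"older class.}

The classical non-hyperbolic examples \cite{Sh1,Ma1,BD,BV} are all robust for the $C^1$
topology. The known necessary conditions for robust transitivity \cite{Ma2,DPU,BDP} also
belong to the $C^1$ topology, since they are proved by perturbations which are not small
in any higher norm. The same is true of the division of $\Diff^1(M)$ into two types of
behavior. Let us say that $f$ is
\begin{itemize}
\item \emph{$C^r$-tame} if the number of chain recurrence classes is finite and constant
on a $C^r$-neighborhood of $f$;
\item \emph{$C^r$-wild} if the generic diffeomorphisms in a $C^r$-neighborhood of $f$
have infinitely many classes.
\end{itemize}
By \cite{BC}, the $C^1$-tame and the $C^1$-wild diffeomorphisms together form a dense
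open subset of $\Diff^1(M)$.

One would like to know how much of this picture describes smooth systems. Smoothness can
create wildness: Newhouse's phenomenon on surfaces \cite{N} comes from intersections of
Cantor sets which are $C^2$-stable, and never $C^1$-stable \cite{Mor}. We are interested
in the opposite effect.

\begin{ques}\label{q.main}
Let $r>1$. Is a $C^r$-robustly transitive attractor of a diffeomorphism also
$C^1$-robustly transitive, at least after an arbitrarily small perturbation? Can a
$C^r$-tame diffeomorphism be $C^1$-wild?
\end{ques}

Differences between $C^1$- and $C^2$-robust transitivity have been found in other
categories of maps, and some related examples are known for diffeomorphisms.
\begin{itemize}
\item Arroyo and Pujals \cite{AP} separate the two notions on surfaces with boundary,
where every perturbation has to preserve the boundary.
\item Iglesias and Portela \cite{IP}, and Morelli \cite{Mo} in higher dimension, separate
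them for endomorphisms with critical points. There a $C^1$-small perturbation can
collapse an open set, which a diffeomorphism cannot do.
\item Tsujii and Zhang \cite{TZ} prove that the time-one maps of generic volume
preserving Anosov flows in dimension three are $C^s$-robustly transitive for large $s$.
These maps are limits of $C^1$-robustly transitive diffeomorphisms, by \cite{BD}.
\end{itemize}
On the wild side, Bonatti, Li and Yang \cite{BLY} built an attracting solid torus in which
generic diffeomorphisms have no attractor, for all $r\ge1$ at once. Bonatti and Shinohara
\cite{BS2} obtained volume hyperbolic examples for $r=1$, and pointed out that their
technique does not apply for $r\ge2$.

We answer both parts of Question~\ref{q.main}.

\begin{theoremalph}\label{t.A}
Let $1<r\le\infty$ and let $M$ be a closed manifold with $\dim M\ge3$. There are a
$C^\infty$ diffeomorphism $f_0$ with an attracting region $U$, an open neighborhood $\cV$
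of $f_0$ in $\Diff^1(M)$, and an open neighborhood $\cU\subset\cV$ of $f_0$ in
$\Diff^r(M)$, such that:
\begin{itemize}
\item for every $f\in\cU$, the set $\La_f$ is a topologically mixing homoclinic class;
\item for $f$ in a $C^1$-open and dense subset of $\cV$, the set $\La_f$ is not even
chain transitive;
\item for $f$ in a $C^1$-residual subset of $\cV$, the region $U$ contains infinitely many
chain recurrence classes and no attractor.
\end{itemize}
\end{theoremalph}

So every $f\in\cU$ has a $C^r$-robustly transitive attractor, while no diffeomorphism in
the $C^1$-open set $\cV\supset\cU$ has a $C^1$-robustly transitive attractor in $U$. The
dynamics outside $U$ can be taken hyperbolic, and this gives the global statement.

\begin{theoremalph}\label{t.B}
For every $1<r\le\infty$ and every closed manifold $M$ with $\dim M\ge3$, there is a
non-empty open subset of $\Diff^r(M)$ whose elements are $C^r$-tame and $C^1$-wild.
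Their chain recurrence classes are homoclinic classes.
\end{theoremalph}

The construction rests on the idea of \cite{BLY}. One may prescribe the maps induced on
the fibers of a partially hyperbolic solenoid map. The expansion of the base forces every
attracting region to meet a given invariant fiber, so there is only one quasi attractor.
Whether it is an attractor is then decided in the fibers. In \cite{BLY} an invariant
fiber contains an area expanding saddle, which produces sources. Here all the fiber maps
are close to maps of an interval, as in \cite{V}, and two of them form a blender
\cite{BD}, which places a point of the quasi attractor on every vertical curve.

When the derivative is H\"older continuous, strong dissipation produces contracted
vertical curves of a definite size. This principle comes from Benedicks and Carleson
\cite{BeC}, and underlies the work of Crovisier and Pujals \cite{CP}. The main new step
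is to turn it into a contraction of the distance to the quasi attractor along
\emph{every} orbit (Lemma~\ref{l.block}). In the $C^1$ topology these curves can be bent
at will, and a periodic orbit can be expelled from the quasi attractor. That mechanism is
due to Bonatti and Shinohara \cite{BS1,BS2}; we include a direct proof for our model.

\subsection{Organization of the paper}
Section~\ref{s.prelim} collects the tools and defines the solenoid map.
Section~\ref{s.torus} proves the main result, Theorem~\ref{t.torus}, on a solid torus.
Theorems~\ref{t.A} and~\ref{t.B} are deduced in Section~\ref{s.global}.
Section~\ref{s.problems} discusses what the examples leave open.

\section{Notations, definitions and preliminaries}\label{s.prelim}

\subsection{Attracting regions and chain recurrence}\label{ss.conley}
We write $C(p)$ for the chain recurrence class of $p$. A \emph{quasi attractor} is a class
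having a basis of neighborhoods which are attracting regions. We use the following facts
from Conley theory \cite{Co}.
\begin{itemize}
\item Each class is chain transitive for the restricted dynamics, and lies in any
attracting region that it meets. Each attracting region contains a quasi attractor. An
attractor is a quasi attractor which is isolated in the chain recurrent set.
\item Let $g$ be a homeomorphism of a compact metric space, and let $Z$ be a compact
invariant set. If $Z=\bigcap_{j\ge0}g^{-j}(W)$ for some compact neighborhood $W$ of $Z$,
then $Z$ is the maximal invariant set of an attracting region of $g^{-1}$. In particular
$Z$ contains every chain transitive set that it meets.
\end{itemize}

\subsection{Preimages of Lipschitz graphs}

\begin{lemm}\label{l.graph}
Let $G=(X,Y)$ be a $C^1$ map from a rectangle $[-1,1]\times J$ to $\RR^2$, and let
$\varphi$ be an $\ell$-Lipschitz function on an interval containing the values of $Y$.
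Assume that $\partial_xX\ge(1+2\ell)c$, where $c>0$ bounds the moduli of the three other
partial derivatives. Assume also that $X-\varphi\circ Y$ is non-positive for $x=-1$ and
non-negative for $x=1$. Then the preimage of the graph $\{x=\varphi(y)\}$ is the graph of
a $1$-Lipschitz function on $J$.
\end{lemm}
\begin{demo}
The function $X-\varphi\circ Y$ increases with $x$ at rate at least $(1+\ell)c$, and is
$(1+\ell)c$-Lipschitz in $y$.
\end{demo}

\subsection{Local perturbations}
An \emph{$\eps$-perturbation} of a planar $C^1$ embedding $G$ is a map $G\circ\psi$, where
$\psi$ is a compactly supported diffeomorphism with $\|D\psi-\mathrm{Id}\|\le\eps$. We use
Franks' lemma \cite{F} in the following form. Let $\eps$ be small and let $A$ be a matrix
with $\|DG(\zeta)^{-1}A-\mathrm{Id}\|\le\eps$. Then $G$ has an $O(\eps)$-perturbation,
supported in an arbitrarily small disk around $\zeta$, which takes the same value at
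$\zeta$ and is affine near $\zeta$ with linear part $A$.

We also use the fragmentation lemma \cite{PS}. A diffeomorphism of a closed surface which
is isotopic to the identity is a finite composition of diffeomorphisms arbitrarily
$C^1$-close to the identity, each supported in one element of a given open cover.

\subsection{A solenoid map with almost one-dimensional fibers}\label{ss.model}
Fix $\alpha\in(0,1)$ with $1+\alpha<r$, and denote by $[\,\cdot\,]_\alpha$ the H\"older
seminorm. Let $S^1=\RR/\ZZ$, let $D\subset\RR^2$ be the closed disk of radius $3$ centered
at the origin, and put $T=S^1\times D$. Points of $D$ are written $z=(x,y)$.

Choose smooth functions $h_1,h_2,h_3\colon\RR\to[-2,2]$, with zero derivative for
$|x|\ge1.1$, such that $|h_1'|,|h_2'|\le\frac34$, $|h_3'|\le\frac54$, and
$$h_1(x)=\tfrac34x-\tfrac12,\qquad h_2(x)=\tfrac34x+\tfrac12,\qquad h_3(x)=\tfrac54x
\qquad\text{for }|x|\le1.$$
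Put $H=1+\max_i[h_i']_\alpha$. Fix positive constants $\chi,\mu,\kappa,\nu,\tau$, in this
order, with
\begin{equation}\label{e.const}
\begin{gathered}
40H(2\chi)^\alpha\le1,\qquad \mu=\chi/2,\qquad \kappa=\mu/40,\\
\nu\le\chi/8,\qquad 80H(2\nu)^\alpha\le\kappa\mu,\qquad \tau=\nu\kappa/4.
\end{gathered}
\end{equation}
In particular $16\chi^\alpha\le1$ and $\nu<0.01$. A last constant $b>0$ is taken small
with respect to all of these.

The base map is $\theta\mapsto21\theta$. Let $I=[-\frac16,\frac16]$,
$I'=[-\frac15,\frac15]$, and $I_i=(i+I)/21$ for $i=0,1,2,3$. The arcs $I_i$ are disjoint,
contained in $I$, and mapped onto $I$. The \emph{itinerary} of $\theta$ is the sequence of
indices of the arcs $I_i$ visited by its orbit, as long as it stays in their union.

Let $\rho\colon\RR\to[0,1]$ be a smooth function, equal to $1$ on $I$ and supported in
$I'$. Put
$$u_\theta(x)=\rho(t)h_i(x)+(1-\rho(t))\cos2\pi\theta\quad\text{if }
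\theta=\tfrac{i+t}{21},\ i\in\{1,2,3\},\ t\in I',$$
and $u_\theta(x)=\cos2\pi\theta$ for all other $\theta$. Thus $u_\theta$ is constant for
$\theta\notin I$ and for $\theta\in I_0$. Let $R_\theta$ be a smooth loop of rotations of
$\RR^2$, equal to $(x,y)\mapsto(-y,x)$ for $\theta\in I$. We define
$$f_0(\theta,z)=(21\theta,g_\theta(z)),\qquad
g_\theta(z)=\big(u_\theta(x),\,\tau\sin2\pi\theta\big)+bR_\theta z.$$

\begin{lemm}\label{l.embed}
The map $f_0$ is an embedding of $T$ in $\Int T$. If $T$ is placed in $\RR^3$ in the
standard way and the degree of the loop $R_\theta$ is suitably chosen, then $f_0$ extends
to a diffeomorphism of $\RR^3$ which is isotopic to the identity with compact support.
\end{lemm}
\begin{demo}
Each $g_\theta$ is either a similarity or a H\'enon-like map. It is injective, with
Jacobian $b^2$. Let $\theta\ne\theta'$ have the same image $t=21\theta=21\theta'$. If
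$t\in I'$ then $\sin2\pi\theta\ne\sin2\pi\theta'$, for otherwise $\theta+\theta'=\frac12$
and $t=\pm\frac14$. If $t\notin I'$, the two fibers are sent near two distinct points of
the ellipse $(\cos2\pi\theta,\tau\sin2\pi\theta)$. In both cases the images are disjoint
when $b$ is small.

The same argument applies along the linear homotopy from $u_\theta$ to $\cos2\pi\theta$.
Hence $f_0$ is isotopic to an orientation preserving parametrization of a tubular
neighborhood of the $(21,1)$ torus knot. This knot is trivial, and the degree of
$R_\theta$ changes the framing by an arbitrary integer. So we can make $f_0$ isotopic to
the inclusion, and the isotopy extension theorem concludes.
\end{demo}

\subsection{Invariant disks and fiber maps}

The next lemma is the usual persistence of a normally expanded foliation \cite{HPS}.

\begin{lemm}\label{l.leaves}
If $f$ is $C^1$-close to $f_0$, then $T$ is the disjoint union of graphs
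$\cD_\theta=\{(\sigma_\theta(z),z):z\in D\}$, $\theta\in S^1$, with
$f(\cD_\theta)\subset\cD_{21\theta}$. In the coordinates
$(\theta,z)\mapsto(\sigma_\theta(z),z)$, which form a homeomorphism of $T$, one has
$$f(\theta,z)=(21\theta,G_\theta(z)).$$
The maps $\sigma_\theta$ and $G_\theta$ are $C^1$ and vary $C^1$-continuously with
$\theta$. As $f\to f_0$ in the $C^1$ topology they tend to $\theta$ and $g_\theta$ in the
$C^1$ topology, uniformly in $\theta$. The same holds for the $C^{1+\alpha}$ topology.

Write $G_\theta^j=G_{21^{j-1}\theta}\circ\dots\circ G_\theta$. There is $C>0$ such that, if
the itineraries of $\theta$ and $\theta'$ have the same first $j+k$ symbols, then
\begin{equation}\label{e.close}
\sup_D|G^j_\theta-G^j_{\theta'}|\le C\,20^{-k}.
\end{equation}
\end{lemm}
\begin{demo}
In the universal cover, write $f=(21\vartheta+e(\vartheta,z),\,g(\vartheta,z))$. Fix a small
$\eta>0$ and let $\|D\sigma'\|\le\eta$. For $f$ close to $f_0$, the preimage of the graph
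of $\sigma'$ is the graph of the function $\sigma$ given by
$21\sigma+e(\sigma,z)=\sigma'(g(\sigma,z))$. It satisfies
$$(21+\partial_\vartheta e-D\sigma'\,\partial_\vartheta g)\,D\sigma
=D\sigma'\,\partial_zg-\partial_ze .$$
The scalar on the left is at least $20$, and $\|\partial_zg\|\le\frac32$. Therefore the
transform $\sigma'\mapsto\sigma$ preserves the bound $\eta$ and divides $C^0$ distances by
at least $20$. It also satisfies $[D\sigma]_\alpha\le\frac15[D\sigma']_\alpha+o(1)$, where
$o(1)$ tends to $0$ with $\eta$ and with the $C^{1+\alpha}$ distance from $f$ to $f_0$.

Let $\sigma_\theta$ be the limit of the $n$-th transforms of the constants $21^n\theta$.
By the fiber contraction theorem, the convergence is $C^1$ and uniform in $\theta$. The
first coordinates along a forward orbit of $f$ form a pseudo orbit of the base map, which
is shadowed by a unique orbit. The graph $\cD_\theta$ is the set of points for which this
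is the orbit of $\theta$. So these graphs partition $T$. The assertions on
$G_\theta(z)=g(\sigma_\theta(z),z)$ follow.

If two itineraries share $k$ symbols, the corresponding functions $\sigma$, hence the
maps $G$, differ by $O(20^{-k})$. Since the maps $G_\theta$ are $2$-Lipschitz, summing
these errors along the composition gives \eqref{e.close}.
\end{demo}

We call $\theta$ the \emph{label} of the points of $\cD_\theta$, and from now on we use the
coordinates of Lemma~\ref{l.leaves}. We fix a $C^1$-open neighborhood $\cV$ of $f_0$, in
the space of embeddings $T\to\Int T$, so small that the maps
$G_\theta=(X_\theta,Y_\theta)$ of every $f\in\cV$ satisfy:
\begin{itemize}
\item[(P1)] $G_\theta(D)\subset\{|z|\le2.2,\ |y|\le2\tau\}$, $\|DG_\theta\|\le2$,
$0<\det DG_\theta\le2b^2$, and $|\partial_yG_\theta|,|\partial_xY_\theta|\le2b$;
\item[(P2)] $\|DG_\theta(z)\|\le2b$ if $\theta\notin I$, if $\theta\in I_0$, or if
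$|x|\ge1.1$;
\item[(P3)] $\|DG_\theta\|\le0.8$ if $\theta\in I_1\cup I_2$;
\item[(P4)] $|X_\theta-h_i|\le4b$ and $|\partial_xX_\theta-h_i'|\le b$ if $\theta\in I_i$,
$i\in\{1,2,3\}$, and $|x|\le1$;
\item[(P5)] the fixed point $z_o$ of the contraction $G_0$ has non-real eigenvalues.
\end{itemize}
For large $C_0$, the cone field $\{|\dot z|\le C_0|\dot\vartheta|\}$ of the original
coordinates is strictly invariant and expanded by $Df_0$. We require that this holds on
$\cV$, and that the disks $\cD_\theta$ are transverse to the cones. Then $o_f=(0,z_o)$ is a
hyperbolic fixed point. Its stable manifold contains $\cD_0$, and its unstable manifold
is a curve tangent to the cones.

Finally, $\cU\subset\cV$ is a $C^{1+\alpha}$-open neighborhood of $f_0$ on which
\begin{itemize}
\item[(P6)] $[DG_\theta]_\alpha\le H$ for every $\theta$.
\end{itemize}

\section{An attracting solid torus which is $C^r$-tame and $C^1$-wild}\label{s.torus}

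\subsection{Statement of the main result}

\begin{theo}\label{t.torus}
Let $\La_f=\bigcap_{n\ge0}f^n(T)$.
\begin{enumerate}
\item For every $f\in\cV$, the class $C(o_f)$ is the only quasi attractor in $T$.
\item For every $f\in\cU$, the set $\La_f$ is the homoclinic class of $o_f$ and is
topologically mixing.
\item Let $\cV_j$ be the set of $f\in\cV$ having a hyperbolic periodic point outside
$C(o_f)$ at distance less than $1/j$ from $o_f$. For every $j\ge1$, the set $\cV_j$ is
$C^1$-open and dense in $\cV$. Each $f\in\cV$ is approximated by elements $f\circ h$ of
$\cV_j$, where $h$ is a diffeomorphism supported in $\Int T$.
\end{enumerate}
\end{theo}

\subsection{First step of the proof: the quasi attractor is unique}
We argue as in \cite{BLY}. The labels of a non-empty open set contain an arc, and some
iterate of this arc is the whole circle. So every attracting region in $T$ meets
$\cD_0\subset W^s(o_f)$, and therefore contains $o_f$. Hence every quasi attractor in $T$
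equals $C(o_f)$. As $T$ contains a quasi attractor, item 1 is proved.

Put $K=\overline{W^u(o_f)}\subset\La_f$ and $K_\theta=\{z:(\theta,z)\in K\}$. The labels of
$W^u(o_f)$ form a connected invariant set which is not a single point. So each $K_\theta$
is a non-empty compact set, and $G_\theta(K_\theta)\subset K_{21\theta}$.

\subsection{Vertical curves meet the quasi attractor}

A \emph{vertical curve} is a graph $\{x=\varphi(y),\ |y|\le2\tau\}$, where $\varphi$ is
$\kappa^{-1}$-Lipschitz and $|\varphi|\le1.2$. The oscillation of $\varphi$ is at most
$4\tau/\kappa=\nu<0.01$.

\begin{prop}\label{p.blender}
Let $f\in\cV$, $\theta\in I$, and let $\Gamma$ be a vertical curve. There is
$z\in\Gamma\cap K_\theta$ such that all the backward iterates of $(\theta,z)$ are defined
and have their labels in $I_1\cup I_2$.
\end{prop}
\begin{demo}
The values of $\varphi$ lie in $[-1.2,0.01]$ or in $[-0.01,1.2]$. These intervals are
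contained in the interiors of $h_1([-1,1])=[-\frac54,\frac14]$ and
$h_2([-1,1])=[-\frac14,\frac54]$, respectively. Choose $i\in\{1,2\}$ accordingly, and put
$\theta_{-1}=(i+\theta)/21\in I_i$. By (P1), (P4) and Lemma~\ref{l.graph}, applied on
$[-1,1]\times[-2\tau,2\tau]$, there is a vertical curve $\Gamma_{1}$ with
$G_{\theta_{-1}}(\Gamma_{1})\subset\Gamma$.

Repeating this, we get labels $\theta_{-j}\in I_1\cup I_2$ and vertical curves $\Gamma_j$
such that the compact sets $G^j_{\theta_{-j}}(\Gamma_j)\subset\Gamma$ are nested. Let $z$
belong to all of them. The set $G^j_{\theta_{-j}}(D)$ contains $z$ and a point of
$K_\theta$. By (P3) its diameter is at most $6\cdot0.8^j$. Hence $z\in K_\theta$.
\end{demo}

\subsection{Robust transitivity in the $C^{1+\alpha}$ topology}\label{ss.holder}

In this section $f\in\cU$. Let $(\theta_j,z_j)_{j\in\ZZ}$ be an orbit in $\La_f$, and let
$(e_x,e_y)$ be the canonical basis of $\RR^2$. We put
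$$d_j=\operatorname{dist}(z_j,K_{\theta_j}),\qquad A_j=DG_{\theta_j}(z_j),$$
and for $j\ge0$,
$$A^{(j)}=A_{j-1}\cdots A_0,\qquad t_j=|A^{(j)}e_x|.$$
By (P1) we have $d_{j+1}\le2d_j$ and $t_j\le2^j$. Let $(v_j,v_j^\perp)$ be the direct
orthonormal basis with $v_j=A^{(j)}e_x/t_j$. In these bases
\begin{equation}\label{e.triangular}
A_j=\begin{pmatrix}t_{j+1}/t_j&c_j\\0&(\det A_j)\,t_j/t_{j+1}\end{pmatrix},
\qquad |c_j|\le2,\quad |c_0|\le2b.
\end{equation}

The first lemma says that an orbit which does not contract $e_x$ too much comes
exponentially close to $K$.

\begin{lemm}\label{l.entry}
Let $m\ge1$. If $t_j\ge2^{-j}$ for $0\le j<m$, then $d_m\le\frac12\chi^m$.
\end{lemm}
\begin{demo}
Write $z_0=(x_0,y_0)$. Assume first that $\theta_0\notin I$ or $|x_0|>1.15$. Then
$t_1\le2b$ by (P2), so $m=1$. If $\theta_0\notin I$, take any $w\in K_{\theta_0}$.
Otherwise, take $w\in K_{\theta_0}$ on the vertical curve $x=\pm1.15$, with the sign of
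$x_0$, by Proposition~\ref{p.blender}. In both cases $\|DG_{\theta_0}\|\le2b$ on the
segment $[z_0,w]$. Hence $d_1\le12b\le\chi/2$.

Assume now that $\theta_0\in I$ and $|x_0|\le1.15$. For $0\le j<m$ we use the chart
$$(X,Y)\in[-1,1]^2\longmapsto z_j+\nu\,(p_jX\,v_j+q_jY\,v_j^\perp),\qquad
p_j=\mu^jt_j,\quad q_j=\frac{\kappa(\mu/4)^j}{t_j}.$$
One has $q_j\le p_j\le\chi^j$. So the image of the chart lies in the ball of radius
$2\nu\chi^j$ around $z_j$, which is contained in $D$.

For $j\le m-2$, let $\tilde G_j$ be the expression of $G_{\theta_j}$ in these charts. It
fixes the origin, and \eqref{e.triangular} gives
$$D\tilde G_j(0)=\begin{pmatrix}1/\mu&c_jq_j/p_{j+1}\\0&4\det A_j/\mu\end{pmatrix}.$$
Both entries of the second column have modulus at most $\frac1{10}$, because
$q_j/p_{j+1}\le2\kappa/\mu$ and $b$ is small. By (P6), at any point of $[-1,1]^2$ each
entry of $D\tilde G_j$ differs from its value at $0$ by at most
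$$H(2\nu\chi^j)^\alpha\,\frac{p_j}{q_{j+1}}
\le H(2\nu)^\alpha\chi^{\alpha j}\,\frac{8\cdot16^j}{\kappa\mu}\le\frac1{10}.$$
Here we used \eqref{e.const}. Thus the entries of $D\tilde G_j$ are everywhere within
$\frac15$ of those of $\operatorname{diag}(1/\mu,0)$.

In particular the second component of $\tilde G_j$ is at most $\frac25$ in modulus. Let
$\varphi$ be $1$-Lipschitz on $[-1,1]$ with $\varphi(0)=0$. The function
$X-\varphi(Y)$, composed with $\tilde G_j$, has modulus at most $\frac25$ on $\{X=0\}$ and
increases with $X$ at rate at least $1$. So Lemma~\ref{l.graph} applies: the preimage of
the graph of $\varphi$ is again a $1$-Lipschitz graph through the origin.

Start with $\{X=0\}$ in the chart of index $m-1$ and pull it back to the chart of index
$0$. We get a curve through $z_0$ whose $(m-1)$-th image lies within $2\nu\chi^{m-1}$ of
$z_{m-1}$. This curve is the graph of a $\kappa^{-1}$-Lipschitz function on the interval
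$|y-y_0|\le\nu\kappa=4\tau$, with values within $\nu$ of $x_0$. As $|y_0|\le2\tau$, it
contains a vertical curve. By Proposition~\ref{p.blender} it meets $K_{\theta_0}$.
Therefore $d_{m-1}\le2\nu\chi^{m-1}$, and $d_m\le4\nu\chi^{m-1}\le\frac12\chi^m$.
\end{demo}

We say that the orbit segment from time $0$ to time $m\ge1$ is a \emph{block} if $m$ is the
first integer with $t_m<2^{-m}$. Blocks starting at other times are defined by shifting
the orbit.

\begin{lemm}\label{l.block}
Along a block of length $m$ one has $d_m\le0.7\,d_0$.
\end{lemm}
\begin{demo}
If $d_0>\chi^m$, this follows from Lemma~\ref{l.entry}. So it is enough to show that
$G^m_{\theta_0}$ is $0.7$-Lipschitz on the ball of radius $\chi^m$ around $z_0$.

For $j<m$, write $A^{(j)}e_y=a_jt_jv_j+\eta_jv_j^\perp$. By \eqref{e.triangular},
$$0<\eta_j=\frac{\det A^{(j)}}{t_j}\le(4b^2)^j,\qquad a_0=0,\qquad
a_{j+1}-a_j=\frac{c_j\eta_j}{t_{j+1}}.$$
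Hence $|a_{m-1}|\le4b+4\sum_{j\ge1}(8b^2)^j$. Moreover
$$A^{(m)}e_y=a_{m-1}A^{(m)}e_x+\eta_{m-1}A_{m-1}v_{m-1}^\perp .$$
The last term has norm at most $2b$ if $m=1$, and at most $8b^2$ if $m\ge2$. As
$|A^{(m)}e_x|<\frac12$ and $b$ is small, we get $\|A^{(m)}\|\le0.6$.

If $|w-z_0|\le\chi^m$, then the iterates of $w$ up to time $m$ stay within $(2\chi)^m$ of
those of $z_0$. By (P6) and \eqref{e.const},
$$\|DG^m_{\theta_0}(w)-A^{(m)}\|\le m2^{m-1}H(2\chi)^{\alpha m}
\le H\big(4(2\chi)^\alpha\big)^m\le0.1 .$$
This gives the Lipschitz bound.
\end{demo}

\begin{demo}[Proof of item 2 of Theorem~\ref{t.torus}]
We first show that $\La_f=K$. Suppose that some orbit in $\La_f$ has $d_0>0$. Given $n$,
cut the orbit segment from time $-n$ to time $0$, starting from the left, into $k\ge0$
consecutive blocks followed by a remainder of length $m\ge0$ which does not begin with a
block.
\begin{itemize}
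\item If $m\ge1$, Lemma~\ref{l.entry} applies to the remainder and gives $d_0\le\chi^m$.
So $m\le m_0$, where $m_0$ does not depend on $n$.
\item Lemma~\ref{l.block} gives $d_0\le2^{m_0}\cdot0.7^k\cdot6$. So $k$ is bounded.
\item If one of the blocks has length $m'$, Lemmas~\ref{l.entry} and~\ref{l.block} give
$d_0\le2^{m_0}\chi^{m'}$. So the lengths of the blocks are bounded.
\end{itemize}
Then $n$ is bounded, which is absurd. Hence $\La_f=K$.

Let $V_1,V_2$ be open sets which meet $\La_f$. Then $V_1$ contains an arc $\gamma$ of
$W^u(o_f)$. This arc is transverse to the disks, so one of its iterates cuts $\cD_0$
transversely. Thus $V_1$ contains a transverse homoclinic point of $o_f$, and $\La_f$ is
the homoclinic class of $o_f$. By the inclination lemma, $f^n(\gamma)$ meets $V_2$ for all
large $n$. Since $\gamma\subset\La_f$, this proves mixing.
\end{demo}

\subsection{Periodic disks with a weak contraction}\label{ss.weak}

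We now fix any $f\in\cV$ and a small $\eps>0$. The constants implicit in $O(\eps)$ depend
only on $f$. The next proposition provides a version of the flexible points of
\cite{BS1}.

\begin{prop}\label{p.weak}
There is a periodic orbit $(\theta_i,\zeta_i)_{i\in\ZZ/n\ZZ}$ passing within $O(\eps)$ of
$o_f$, whose labels have minimal period $n>1$, with the following properties. Write
$F_i=G_{\theta_i}$.
\begin{enumerate}
\item[(a)] The maps $F_i$ have $O(\eps)$-perturbations $F_i'$, supported in arbitrarily
small disks around the points $\zeta_i$, with $F_i'(\zeta_i)=\zeta_{i+1}$, such that
$F'=F'_{n-1}\circ\dots\circ F'_0$ is a contraction of $D$. Each $F_i'$ is affine near
$\zeta_i$, with linear part $A_i'$, and $\Pi=A'_{n-1}\cdots A'_0$ has trace zero.
\item[(b)] There are matrices $A_i''=A_i'+O(\eps)$ such that $1$ is an eigenvalue of
$A''_{n-1}\cdots A''_0$.
\end{enumerate}
\end{prop}
\begin{demo}
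\emph{A reference orbit.} The label $\frac3{20}\in I_3$ is fixed. As
$h_3([-1,1])=[-\frac54,\frac54]$, Lemma~\ref{l.graph} allows us to pull back a vertical
curve by $G_{3/20}$ indefinitely. A limit of these preimages is a vertical curve $\Gamma$
whose forward iterates stay in $\{|x|\le1\}$. In this region $DG_{3/20}$ preserves the cone
$|\dot y|\le|\dot x|$ and multiplies $|\dot x|$ by at least $1.2$ on it.
Proposition~\ref{p.blender}, applied to $\Gamma$, gives an orbit
$(\bar\theta_j,z_j)_{j\in\ZZ}$ with itinerary $(s_j)$ such that:
\begin{itemize}
\item $s_j\in\{1,2\}$ for $j<0$, and $s_j=3$ for $j\ge0$;
\item $\|DG^j_{\bar\theta_0}(z_0)\|\to\infty$ as $j\to+\infty$.
\end{itemize}

Choose $\varrho\in(0,\eps)$ such that $DG_\theta(z)$ varies by at most $\eps$ when $\theta$
and $z$ vary by at most $6\varrho$. With $C\ge1$ as in \eqref{e.close}, fix $k\ge2$ with
$$6\cdot0.8^k+C20^{-k}\le\varrho,\qquad 2\pi/k\le\eps .$$
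The integer $l$ below will be large compared with $k$.

\smallskip
\emph{A neutral stretch.} Let $B$ be the closed ball of radius $\varrho$ around $z_{-l}$.
For $j\ge-l$, let $\Theta_j$ be the set of labels whose itinerary begins with
$s_{-l}\cdots s_{j+k}$, and put
$$M_j=\max\{\|DG_\theta^{\,l+j}(z)\|:\theta\in\Theta_j,\ z\in B\}.$$
We have $M_j\le1$ for $j\le0$ by (P3). Also $M_{j+1}\le2M_j$, and the sequence is
unbounded because of the reference orbit. Let $m\ge1$ be the first integer with $M_m>1$.
Then $M_j\le2$ for all $j\le m$. Together with \eqref{e.close}, this gives
$$|G_\theta^{\,l+j}(z)-z_j|\le3\varrho\qquad
\text{for }\theta\in\Theta_m,\ z\in B,\ -l\le j\le m.$$
So along any two orbits starting in $\Theta_m\times B$, the $l+m$ first derivatives of the
fiber maps are termwise $\eps$-close.

\smallskip
\emph{The periodic orbit.} Let $\theta_0$ be the periodic label whose itinerary repeats
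the word
$$s_{-l-k}\cdots s_{m+k}\,\underbrace{0\cdots0}_{3k},$$
and put $\theta_i=21^i\theta_0$. The word contains a single run of zeros, so its length
$n=l+m+5k+1$ is the minimal period. By (P3) and \eqref{e.close}, the first $k$ fiber maps
send $D$ into $B$. The next $l+m$ maps, which we call the \emph{neutral stretch}, have a
composition which is $2$-Lipschitz on $B$. Hence the composition of all the maps before
the zeros is $2^{k+2}$-Lipschitz on $D$. Each of the last $3k$ maps is $2b$-Lipschitz by
(P2). So the return map is a contraction, and its fixed point gives the orbit $(\zeta_i)$.

Consider the $k$ middle zeros. At these times, (P2) and \eqref{e.close} show that
$\theta_i$ and $\zeta_i$ are within $\varrho$ of $0$ and $z_o$. So the orbit passes within
$O(\eps)$ of $o_f$, and at these times $DF_i(\zeta_i)$ is $\eps$-close to $A=DG_0(z_o)$.

\smallskip
\emph{Proof of (a).} By (P5), $A$ is a similarity for some Euclidean structure. Let
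$\Rot_t$ be the rotations for this structure. For $t\in[0,2\pi]$, replace the $k$ middle
matrices by $\Rot_{t/k}A$, which changes them by $O(\eps)$. Up to a cyclic permutation, the
product along the orbit becomes $\Rot_tP$, with $P$ independent of $t$. Since
$\Rot_\pi=-\mathrm{Id}$, its trace vanishes for some $t$. This defines the matrices $A_i'$.

We realize them by Franks' lemma. At the other times the derivative is not changed, so
the perturbations there can be taken as small as we like. Then the composition of the
maps before the zeros is $2^{k+3}$-Lipschitz, and each of the last $3k$ maps is
$\frac12$-Lipschitz. Thus $F'$ is a contraction.

\smallskip
\emph{Proof of (b).} On the neutral stretch, replace also the matrices by those along an
orbit from $\Theta_m\times B$ which realizes $M_m$. The cyclic product becomes $\Rot_tP'$,
where $\det P'>0$. The matrix $P'$ is the product of one matrix of norm $M_m\in(1,2]$ and
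of $5k+1$ matrices which are bounded together with their inverses. So $\|P'\|$ and
$\|P'\|^{-1}$ are bounded independently of $l$.

By the polar decomposition, $\Rot_tP'$ is symmetric and positive definite, for the
Euclidean structure above, for some $t$. Its largest eigenvalue $\lambda$ is the norm of
$P'$ for that structure. We multiply all the matrices by $\lambda^{-1/n}$, which is
$\eps$-close to $1$ if $l$ is large. This defines the matrices $A_i''$.
\end{demo}

\subsection{$C^1$-density of $\cV_j$}

We keep the notation of Proposition~\ref{p.weak}, and take $\zeta_i$ as the origin of the
$i$-th disk. For $1\le i\le n$, let $\De_i$ be the union of the disks $G_{\theta}(D)$,
where $\theta$ runs over the twenty preimages of $\theta_i$ other than $\theta_{i-1}$.
Orbits of $f$ can enter the union of the periodic disks only through the sets $\De_i$.
Following \cite{BS1,BS2}, we create a second periodic orbit in these disks, and divert all
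the entering orbits away from it.

\begin{prop}\label{p.planar}
The maps $F_i$ have $O(\eps)$-perturbations $\tilde F_i$, supported in arbitrarily small
disks around the points $\zeta_i$, such that:
\begin{itemize}
\item $(\zeta_i)$ is an attracting periodic orbit of the cyclic sequence $(\tilde F_i)$,
and its basin contains every $\De_i$;
\item the sequence has another periodic orbit $(\xi_i)$, contained in these small disks.
\end{itemize}
\end{prop}
\begin{demo}
\emph{The space of orbits.} Since $\Pi$ has trace zero and $0<\det\Pi<1$, it is a
contracting similarity for some Euclidean structure, and $\Pi^4$ is a homothety. We call
\emph{ellipse} a closed ball centered at $0$ for this structure. Fix an ellipse
$V_0\subset F'(D)$ so small that its successive images during one period stay in the
regions where the maps $F_i'$ are linear. The quotient $\TT=(\RR^2\setminus\{0\})/\Pi$ is a
torus. Every $F'$-orbit in $D\setminus\{0\}$ enters $V_0$, so it has a \emph{class} in
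$\TT$. The resulting map $\pr\colon D\setminus\{0\}\to\TT$ is a local diffeomorphism, and
is injective on $D\setminus F'(D)$.

As $f$ is injective, the set
$$\De=\bigcup_{i=1}^nF'_{n-1}\circ\dots\circ F'_i(\De_i)$$
is a finite union of disjoint closed disks in $D\setminus F'(D)$. (The term $i=n$ is
$\De_n$.) So $\pr(\De)$ is a finite union of disjoint embedded closed disks in $\TT$. The
remaining perturbations will be supported in the sets $F'_{i-1}\circ\dots\circ F'_0(V_0)$,
$0\le i<n$. They do not affect the orbits going from the sets $\De_i$ to $\De$.

\smallskip
\emph{A second periodic orbit.} Consider the linear maps $A_i'$ on the whole plane. By
Franks' lemma we make them equal to $A_i''$ near $0$. The return map then has a segment of
fixed points, and we choose one of them, $\xi_0\ne0$. We apply the lemma again, in
neighborhoods of $0$ avoiding the orbit of $\xi_0$, to restore the maps $A_i'$ near $0$.
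This gives $O(\eps)$-perturbations $E_i$ of the maps $A_i'$. Their composition $E$ has a
sink at $0$ and fixes $\xi_0$. Let $V_*$ be an ellipse such that the $i$-th perturbation is
supported in $A'_{i-1}\cdots A'_0(V_*)$ for each $i$. Then $E=\Pi$ outside $V_*$, and
$\xi_0\in V_*$.

The Jacobian of $E$ is everywhere less than $\frac12$. The basin $W$ of $0$ is open and
$E(W)=W$, so it has infinite area. Therefore the $\Pi$-orbits of the points of
$W\setminus V_*$ form a non-empty open set $\mathcal O\subset\TT$. Every point outside $V_*$
whose class is in $\mathcal O$ belongs to $W$.

Conjugating all the maps $E_i$ by a power of the homothety $\Pi^4$ changes neither the
size of the perturbations nor the set $\mathcal O$. In this way $V_*$ can be made as small
as we like.

\smallskip
\emph{Moving the entering orbits.} There is a diffeomorphism $\Psi$ of $\TT$, isotopic to
the identity, with $\Psi(\pr\De)\subset\mathcal O$. Cover $\TT$ by finitely many small
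disks, and choose a lift of each of them to $\RR^2\setminus\{0\}$. By the fragmentation
lemma, $\Psi=\Psi_J\circ\dots\circ\Psi_1$, where each $\Psi_j$ is supported in one of these
disks, and its lift $\tilde\Psi_j$ to the chosen disk $B_j$, extended by the identity,
satisfies $\|D\tilde\Psi_j-\mathrm{Id}\|\le\eps$.

This bound is preserved under conjugacy by powers of $\Pi^4$. So we may assume that
$B_j\subset V_{j-1}\setminus V_j$ for some ellipses $V_0\supset V_1\supset\dots\supset V_J$.
We then shrink $V_*$ so that $V_*\subset V_J$.

Define $\tilde F_i$ by replacing $F_i'$ with $E_i$ on $A'_{i-1}\cdots A'_0(V_*)$, and by
precomposing the map of index $0$ with all the $\tilde\Psi_j$. These modifications have
disjoint supports, so $\tilde F_i$ is an $O(\eps)$-perturbation of $F_i$.

Consider the new orbit of a point of $\De$ with class $c$. The ellipses are forward
invariant, so the orbit can meet the disks $B_j$ only in increasing order. It meets $B_j$
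exactly when its current class is in $\pr(B_j)$. In that case it meets it once, and the
class is replaced by its image under $\Psi_j$. Otherwise $\Psi_j$ fixes the class. So the
orbit eventually coincides with the $E$-orbit of a point outside $V_*$ whose class is
$\Psi(c)\in\mathcal O$. Hence it converges to $0$.
\end{demo}

\begin{demo}[Proof of item 3 of Theorem~\ref{t.torus}]
Let $f\in\cV_j$. Since $C(o_f)$ is a quasi attractor, some attracting region contains
$o_f$ and avoids the given hyperbolic periodic orbit. This situation persists, so $\cV_j$
is open.

For density, take $f\in\cV$ and apply Proposition~\ref{p.planar}. Write
$\tilde F_i=F_i\circ\psi_i$, where $\psi_i$ is supported in a disk of radius $\delta$. Near
$\cD_{\theta_i}$, use the $C^1$ coordinates $(s,z)=(\vartheta-\sigma_{\theta_i}(z),z)$ and put
$$h(s,z)=\big(s,\ z+\rho(s/\delta)(\psi_i(z)-z)\big).$$
Extend $h$ by the identity. When $\delta$ is small these $n$ supports are disjoint and
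avoid $\cD_0$. As $|\psi_i(z)-z|=O(\eps\delta)$ and $D\sigma_{\theta_i}$ is continuous, $h$
is $O(\eps)$-close to the identity in the $C^1$ topology. The map $g=f\circ h$ belongs to
$\cV$ and satisfies $o_g=o_f$. It permutes the disks $\cD_{\theta_i}$, and induces the maps
$\tilde F_i$ on them.

Let $Z$ be the set of points of $\La_g\cap\bigcup_i\cD_{\theta_i}$ which are not attracted
by the orbit $(\zeta_i)$. It is compact, forward invariant, and contains $(\xi_i)$. It is
also backward invariant. Indeed, $g(T)=f(T)$ and $g(\cD_{\theta_{i-1}})=f(\cD_{\theta_{i-1}})$.
So a point of $\La_g\cap\cD_{\theta_i}$ whose preimage is not in $\cD_{\theta_{i-1}}$ lies
in $\De_i$, and is attracted by $(\zeta_i)$.

Let $W$ be a small compact neighborhood of $Z$ in $\La_g$, disjoint from $(\zeta_i)$. The
periodic disks are normally expanded. So a forward orbit which stays in $W$ lies in these
disks, hence in $Z$. By Section~\ref{ss.conley}, $Z$ contains the chain recurrence class
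of $(\xi_i)$. As $o_g\notin Z$, the orbit $(\xi_i)$ is disjoint from $C(o_g)$.

Some attracting region therefore contains $o_g$ and avoids this orbit. An arbitrarily
small perturbation near the orbit makes it hyperbolic and keeps this attracting region.
The orbit passes within $O(\eps)$ of $o_f$, so the resulting map is in $\cV_j$ when
$\eps$ is small. This ends the proof of Theorem~\ref{t.torus}.
\end{demo}

\section{Tame and wild diffeomorphisms of closed manifolds}\label{s.global}

\subsection{Proof of Theorem~\ref{t.A} in dimension three}
By Lemma~\ref{l.embed}, $f_0$ extends to a diffeomorphism of $M$ supported in a ball. We
take $U=T$, and we consider the diffeomorphisms whose restrictions belong to $\cV$ and to
$\cU$. Since $1+\alpha<r$, the second condition is $C^r$-open.

The first assertion of Theorem~\ref{t.A} is item 2 of Theorem~\ref{t.torus}. The second
one holds on $\cV_1$. For $f\in\bigcap_j\cV_j$, the class $C(o_f)$ is accumulated by
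periodic points of other classes. So there are infinitely many classes, and $C(o_f)$ is
not an attractor. As it is the only quasi attractor in $T$, there is no attractor in $T$.

\subsection{Proof of Theorem~\ref{t.A} in higher dimensions}
Let $d=\dim M\ge4$. By Lemma~\ref{l.embed}, we may regard $f_0$ as a diffeomorphism of
$S^3$ isotopic to the identity. Embed $S^3\times\DD^{d-3}$ in a ball of $M$. The map
$(p,v)\mapsto(f_0(p),\lambda v)$ is isotopic to the inclusion, so it extends to a
diffeomorphism of $M$. We take $\lambda>0$ so small that $S^3\times\{0\}$ is $2$-normally
contracted, and we put $U=T\times\DD^{d-3}$.

By \cite{HPS}, for every $C^1$-close $f$ the maximal invariant set in
$S^3\times\DD^{d-3}$ is a $C^1$ graph over $S^3$. The induced diffeomorphism $\bar f$ of
$S^3$ depends $C^1$-continuously on $f$. The set $\La_f$ is the graph over $\La_{\bar f}$,
and the chain recurrence classes, attractors and homoclinic classes of $f$ in $U$
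correspond to those of $\bar f$ in $T$.

Fix $r'$ with $1+\alpha<r'<\min(r,2)$. If $f$ is $C^r$-close to the product map, the
$C^{r'}$ section theorem \cite{HPS} bounds the $C^{r'}$ norm of the graph, hence that of
$\bar f$. By interpolation, $\bar f$ is $C^{1+\alpha}$-close to $f_0$. This gives the first
assertion.

A diffeomorphism $h$ of $S^3$ which is $C^1$-close to the identity lifts to the graph. It
extends to a diffeomorphism $\hat h$ of $M$, $C^1$-close to the identity, by a cutoff in the
normal direction. The map $f\circ\hat h$ preserves the graph and induces $\bar f\circ h$.
Hence the sets $\{f:\bar f|_T\in\cV_j\}$ are open and dense near the product map, and we
conclude as in dimension three.

\subsection{Proof of Theorem~\ref{t.B}}
Let $F$ be the diffeomorphism given by Theorem~\ref{t.A}. After rounding the corners, $U$
is a smooth compact submanifold with boundary. By a theorem of Shub \cite{Sh2} (see also
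\cite{SS}), there is an arbitrarily $C^0$-small smooth isotopy $(F_t)$ from $F$ to a
diffeomorphism $F_1$ which satisfies Axiom A and strong transversality. We may assume that
$F_t(U)\subset\Int U$ for all $t$. The isotopy extension theorem gives a diffeomorphism
$\Phi$, supported in $\Int U$, with $\Phi\circ F_1=F$ on $U$.

The diffeomorphism $\Phi\circ F_1$ coincides with $F$ on $U$, so the conclusions of
Theorem~\ref{t.A} hold near it. It has the same maximal invariant set in $M\setminus U$ as
$F_1$, and coincides with $F_1$ near that set. So its chain recurrent set outside $U$ is a
finite union of hyperbolic basic sets. For $C^1$-close diffeomorphisms, the classes outside
$U$ are the continuations of these basic sets. For $C^r$-close diffeomorphisms there is
exactly one more class, the homoclinic class $\La_f$. These diffeomorphisms are therefore
$C^r$-tame. They are $C^1$-wild by the last assertion of Theorem~\ref{t.A}.

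\section{Comments and problems}\label{s.problems}

\subsection{Where smoothness is used}
The H\"older bound (P6) enters only in Lemmas~\ref{l.entry} and~\ref{l.block}. It gives the
contracted curves a size which does not depend on the orbit, so that they cannot avoid the
blender. The perturbations of Proposition~\ref{p.planar} are rescaled by homotheties, which
preserve their $C^1$ size and increase their H\"older size. Theorem~\ref{t.torus} shows
that this loss is not a defect of the method of \cite{BS1,BS2}: near $f_0$, no
$C^{1+\alpha}$-small perturbation at all can expel an orbit. This does not exclude other
volume hyperbolic classes which are $C^r$-wild, as asked for in \cite{BS2}.

Our constant $b$ depends on $\alpha$.

\begin{prob}
Is there a $C^1$-wild diffeomorphism which is $C^r$-tame for all $r>1$ at once?
\end{prob}

\subsection{Transitivity on the whole manifold and domination}
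The attractors built here are proper subsets of $M$, and the room left around them is
used to expel orbits. They also carry a dominated splitting, with a uniformly expanded
line bundle and an area contracting plane bundle. So they satisfy the necessary conditions
for $C^1$-robust transitivity found in \cite{DPU,BDP}. The two following problems are not
settled by this paper.

\begin{prob}
For $r>1$, is every diffeomorphism which is $C^r$-robustly transitive on a whole closed
manifold a $C^1$-limit of $C^1$-robustly transitive diffeomorphisms?
\end{prob}

\begin{prob}
For $r>1$, does every non-periodic $C^r$-robustly transitive attractor admit a dominated
splitting?
\end{prob}

\end{document}
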